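# A Sharp Stability Theorem for Spike-triggered Averages from Single Neurons under Optogenetic Stimulation

Claude

*Autonomous unpublished manuscript*

The spike-triggered average (STA) is the standard summary of a neuron's response to a random stimulus, and it is the statistic through which a logistic spike train model learns its stimulus filter. Under Gaussian stimuli it is proportional to the filter. Optogenetic stimuli are binary, and proportionality then fails. We determine how much the STA reveals under Bernoulli flashes. For a fixed flash rate, an STA known to precision $\varepsilon^{C\log\log(1/\varepsilon)}$ determines the spiking probabilities of a threshold or generalized linear neuron to mean error $\varepsilon$, whatever the length and size of its filter. This precision is also necessary, up to the constant $C$. The result settles the stability of Chow's 1961 theorem on threshold functions, for which the best exponent known to us was of order $\log^2(1/\varepsilon)$. It also shows that every threshold neuron with $n$ inputs has an $\varepsilon$-approximation with integer weights of size $\sqrt n\,(1/\varepsilon)^{O(\log\log(1/\varepsilon))}$, matching the known lower bound in its dependence on $\varepsilon$. We further obtain the worst-case sensitivity of logistic fitting to misspecification, an extension to unknown link functions, and the cost of making flashes sparse.

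## 1. Introduction

In 1961, Chow proved that a threshold unit with binary inputs is determined by two quantities: how often it fires, and the average of the inputs that make it fire [1]. Neurophysiologists know the second quantity as the spike-triggered average. For a linear-nonlinear neuron under Gaussian white noise, the STA is a multiple of the neuron's filter [2]. Without spherical symmetry it can point in a different direction [3]. Chow's theorem says that for a threshold neuron the information is still there, but not whether it survives a small error in the STA.

Optogenetics makes this a practical question. Luo, Gee, Sohal and Small [4] drove a prefrontal circuit with independent random light flashes and recorded a single neuron. Few flash patterns occurred twice, so the response had to be inferred from averages over different patterns. They remarked that the behavior of the STA outside the Gaussian setting is poorly understood, and they fitted logistic models instead. Likelihood fitting does not avoid the issue, because the likelihood equations for a logistic stimulus filter require the fitted model to reproduce the observed STA. We therefore ask three questions: (1) how precisely must the STA be known to determine the spiking probabilities; (2) how far can a logistic fit be from a neuron that is only approximately logistic, as a neuron inside a circuit will be; and (3) how do the answers change when the flashes are sparse?

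For threshold neurons and flash probability $1/2$, question (1) is the stability problem for Chow parameters. Goldberg [5] gave a bound that depends on the number of inputs, and O'Donnell and Servedio [6] removed that dependence. De, Diakonikolas, Feldman and Servedio [7] showed that precision $\varepsilon^{O(\log^2(1/\varepsilon))}$ suffices. A closely related problem asks how large integer weights must be to approximate a threshold function [8, 9]. There the upper bound of [7] is $\sqrt n\,(1/\varepsilon)^{O(\log^2(1/\varepsilon))}$, while Håstad's construction [10] gives the lower bound $(1/\varepsilon)^{\Omega(\log\log(1/\varepsilon))}$.

In this paper, we close both gaps. We show that a filter whose output often falls in one short interval lies near a lattice subspace of low dimension and small determinant. Within that subspace the filter can be shortened without changing the response to typical flash patterns. The argument applies to every flash probability and to every monotone link, with no smoothness assumption and no bound on the coefficients.

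The rest of the paper is organized as follows. Section 2 describes the experiment. Section 3 introduces the models and states the stability theorem. Section 4 applies it to model fitting and to integer weights, and Section 5 shows that the bounds are sharp. Section 6 discusses open problems, and Section 7 contains the proofs.

## 2. A Random-flash Experiment

Time is divided into bins, and each bin contains a flash independently with probability $p$. In [4] the bins last 5 ms and $p$ is about $0.14$. We assume $0<p\le 1/2$, since otherwise light and dark bins can be exchanged. The vector $x\in\{0,1\}^n$ records the flashes in the $n$ most recent bins. The window length $n$ is arbitrary.

Write $q=p(1-p)$ and $\tilde x=(1,(x-p\mathbf 1)/\sqrt q)$. For a random variable $Y\in[-1,1]$, define
$$\chi(Y)=E[Y\tilde x]\in\mathbb R^{n+1}.$$
If $Y$ is the spike indicator or its conditional probability, the first coordinate of $\chi(Y)$ is the firing probability. The others are the standardized mean flash pattern preceding a spike, multiplied by the firing probability. We call $\chi(Y)$ the STA. For $p=1/2$ it is the vector of Chow parameters.

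We write $|\cdot|$ for the Euclidean norm and $\|h\|_2=(Eh^2)^{1/2}$. The coordinates of $\tilde x$ are orthonormal, so every affine function $h$ of $x$ satisfies
$$E[Yh]\le \|h\|_2\,|\chi(Y)|,\qquad\text{and}\qquad |\chi(Y)|\le\|Y\|_2. \tag{1}$$

## 3. Model

We first describe the neurons considered. We then state two lemmas about linear filters and deduce the stability theorem from them.

### 3.1. Model Assumptions

A *threshold neuron* spikes with probability $g(x)=1\{w\cdot x>a\}$. A *logistic neuron* spikes with probability $g_v(x)=\sigma(v\cdot\tilde x)$, where $\sigma(t)=1/(1+e^{-t})$. More generally, we consider
$$P(\text{spike}\mid x,U)=\varphi(v\cdot\tilde x,U), \tag{2}$$
where $\varphi$ is measurable, takes values in $[0,1]$, and is nondecreasing in its first argument. The variable $U$ may contain the spike history or input from the rest of the circuit, and it may depend on $x$ in any way. Model (2) includes the filter-based generalized linear models for binary spikes discussed in [4].

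Throughout, $m_0$ is a sufficiently large absolute constant. We call an integer $m$ *admissible* if $m\ge\max(m_0,1/p)$. To reach accuracy $\varepsilon$, we will take $m$ of order $p^{-1}\log(1/\varepsilon)$.

### 3.2. Choice of a Shorter Filter

The obstacle to stability is that $w\cdot x$ can fall very near the threshold with substantial probability. The first lemma describes the filters for which this happens. A subspace $F\subset\mathbb R^n$ is *rational* if it is spanned by integer vectors. We write $\det F$ for the volume of a fundamental domain of the lattice $F\cap\mathbb Z^n$, with $\det\{0\}=1$.

**Lemma 1.** *Let $m$ be admissible, and suppose that $P(|w\cdot x-a|\le1)\ge e^{-pm}$ for some $a$. Then there is a rational subspace $F$ with*
$$\dim F\le m,\qquad \det F\le m^{4m},\qquad \operatorname{dist}(w,F)\le m^{3m}.$$

None of these bounds involves $n$. The component of $w$ in $F$ may be enormous, but it sees a typical flash pattern only through a few integer linear forms. It can therefore be replaced by a moderate vector.

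**Lemma 2.** *Let $m$ be admissible and $w\in\mathbb R^n$. There is a function $H(x)=w'\cdot(x-p\mathbf 1)$ with the following property. For every $a$, let $f$ equal $1$ where $w\cdot x>a$ and $-1$ elsewhere. Then there is a number $b$ such that*
$$\|H-b\|_2\le m^{10m},\qquad E\big(1-f\,(H-b)\big)_+\le 2e^{-pm}.$$

Thus a single short filter reproduces every threshold of $w$ with unit margin, up to a small expected shortfall. Since the cube is finite, the lemma also covers sets of the form $\{w\cdot x\ge a\}$.

### 3.3. Stability of the Spike-triggered Average

**Theorem 1.** *Let $m$ be admissible. For $[0,1]$-valued random variables $Y$ and $Y'$, put $\Delta=|\chi(Y)-\chi(Y')|$. The inequality*
$$E|Y-Y'|\le 2e^{-pm}+m^{10m}\Delta \tag{3}$$
*holds in each of the following cases:*

*(a) $Y$ is the response of a threshold neuron, and $Y'$ is arbitrary;*

*(b) $Y=\varphi(v\cdot\tilde x,U)$ and $Y'=\varphi(v'\cdot\tilde x,U)$ as in (2), with arbitrary $v$ and $v'$.*

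*(c) If instead $Y=\varphi(w\cdot x)$ with $\varphi$ nondecreasing, and $Y'$ is any predictor with values in a set $\Lambda$ of size $K$, then*
$$E|Y-Y'|\le 2Ke^{-pm}+m^{10m}\Big(\Delta+\sum_{\theta\in\Lambda}\big|E[(Y-\theta)1\{Y'=\theta\}]\big|\Big).$$

For fixed $p$, taking $m$ of order $\log(1/\varepsilon)$ in (3) shows that $\Delta\le\varepsilon^{C\log\log(1/\varepsilon)}$ implies $E|Y-Y'|\le\varepsilon$, where $C$ depends only on $p$. In part (b), both filters are evaluated on the same history $U$, as in likelihood fitting.

Part (c) is a counterpart of the Gaussian result that the link need not be known. Its last term is the calibration error, which vanishes when the neuron fires with frequency $\theta$ in the bins where $Y'$ predicts $\theta$. A calibrated predictor that reproduces the STA is therefore close to the true spiking probability.

### 3.4. Comparison with Existing Approaches

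Table 1 lists the earlier bounds known to us.

**Table 1.** Bounds for threshold neurons with $p=1/2$ and target error $\varepsilon$.

| Source | Sufficient precision of the STA | Sufficient size of integer weights |
|---|---|---|
| Goldberg [5] | $(\varepsilon/n)^{O(\log(n/\varepsilon)\log(1/\varepsilon))}$ | |
| Servedio [8]; O'Donnell and Servedio [6] | $2^{-\tilde O(1/\varepsilon^2)}$ | $\sqrt n\,2^{\tilde O(1/\varepsilon^2)}$ |
| Diakonikolas and Servedio [9] | | $\mathrm{poly}(n)\,2^{\tilde O(\varepsilon^{-2/3})}$ |
| De et al. [7] | $\varepsilon^{O(\log^2(1/\varepsilon))}$ | $\sqrt n\,(1/\varepsilon)^{O(\log^2(1/\varepsilon))}$ |
| This paper | $\varepsilon^{O(\log\log(1/\varepsilon))}$ | $\sqrt n\,(1/\varepsilon)^{O(\log\log(1/\varepsilon))}$ |

The geometric proofs in [5, 7] remove one dimension at a time and lose a factor at each step. We treat all the relevant dimensions through one determinant.

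Lemma 1 is an inverse Littlewood–Offord theorem, and its proof combines known devices. These are the dissociated sets of Tao and Vu [11], the Fourier method of Halász [12], and the study of integer points near the line through $w$, as in Rudelson and Vershynin [13]. Halász-type bounds were already applied to threshold functions in [9]. The inverse theorems in [11, 14] concern probabilities that are polynomially small in $n$, and they allow exceptional coordinates. Here we need a determinant bound that covers all coordinates and is free of $n$.

The use of Cramer's rule in Lemma 2 goes back to Muroga, Toda and Takasu [15]. The pairing of calibration with moment matching in part (c) appears in [16, 17], for Lipschitz links and bounded filters.

## 4. Analysis of Fitted Models

### 4.1. Model Fit from the STA

The STA can be inverted by gradient descent on the expected negative log-likelihood, a criterion studied in [18]. The procedure below is a logistic version of the reconstruction algorithm in [7].

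Let $\hat\chi$ estimate the STA to precision $\delta$, and start from $v=0$. At each step, estimate $\chi(g_v)$ from $\lceil 20(n+1)\delta^{-4}\rceil$ freshly simulated flash patterns, and subtract $\hat\chi$ to obtain a vector $d$. Stop if $|d|\le4\delta$. Otherwise replace $v$ by $v-d$.

**Theorem 2.** *Let $m$ be admissible and $\delta=m^{-11m}$. Let $g$ be a threshold or logistic neuron, and suppose that $|\hat\chi-\chi(g)|\le\delta$. With probability at least $0.95$, the procedure stops after $O(n^2\delta^{-6})$ operations and returns $v$ with $E|g-g_v|\le3e^{-pm}$.*

Operations here include arithmetic, evaluations of $\sigma$, and Bernoulli draws. If $g$ is a threshold neuron, then $1\{v\cdot\tilde x>0\}$ disagrees with it with probability at most $6e^{-pm}$. The approximate Chow parameters problem is therefore solved in time $n^2(1/\varepsilon)^{O(\log\log(1/\varepsilon))}$.

The empirical STA from $N$ independent observations has mean squared error at most $(n+1)/N$. For fixed $p$, it follows that $n(1/\varepsilon)^{O(\log\log(1/\varepsilon))}$ observations suffice.

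### 4.2. Model Misspecification

**Corollary 1.** *Fix $p$. Let $g(x)$ be any spiking probability with $E|g-g^*|\le\eta$ for some threshold or logistic neuron $g^*$. Suppose that $|\chi(g)-\chi(g_{\hat v})|\le\sqrt\eta$, as holds for any maximizer $\hat v$ of the expected log-likelihood. Then, for all sufficiently small $\eta$,*
$$E|g-g_{\hat v}|\le\eta^{\,c_p/\log\log(1/\eta)},$$
*where $c_p>0$ depends only on $p$.*

The fit thus approaches the truth as the misspecification vanishes, uniformly over window lengths and filters.

### 4.3. Precision of the Weights

**Theorem 3.** *Let $m$ be admissible. Every threshold neuron agrees, with probability at least $1-5e^{-pm}$, with a threshold neuron whose filter is an integer vector of Euclidean norm at most $\sqrt n\,m^{11m}$.*

For fixed $p$, error $\varepsilon$ therefore requires at most $\frac12\log_2 n+O(\log(1/\varepsilon)\log\log(1/\varepsilon))$ bits per weight. The factor $\sqrt n$ in the size of the weights is necessary [8].

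## 5. Worst-case Neurons

We now show that these bounds cannot be improved. The examples chain together copies of Håstad's function [10], in such a way that every decisive pattern contains few flashes.

**Theorem 4.** *There is an absolute constant $C_0$ with the following property. Let $0<\varepsilon\le p^{C_0}$, put $k=\log(1/\varepsilon)$, and define*
$$\eta=\exp\Big(-\frac{k}{1024\,p}\,\log\frac{k}{\log(1/p)}\Big).$$
*Then $\eta\le\varepsilon$, and for some $n$ there is a threshold neuron $g$ such that the following hold.*

*(a) Flip the response of $g$ with probability $\eta$, and let $g_{\hat v}$ be the logistic neuron that maximizes the resulting expected log-likelihood. Then $|\chi(g)-\chi(g_{\hat v})|\le\eta$, but $E|g-g_{\hat v}|\ge2\varepsilon$.*

*(b) Every threshold neuron with an integer filter that disagrees with $g$ with probability at most $\varepsilon$ has a weight of absolute value at least $1/\eta$.*

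Since $g$ is a limit of logistic neurons, part (a) also gives two logistic neurons that differ by $\varepsilon$ and whose STAs differ by at most $2\eta$. The fit in part (a) is at distance at least $\varepsilon$ from the flipped neuron as well. Hence, for fixed $p$, the rate in Corollary 1 is sharp up to the constant $c_p$. In particular, the worst-case error of logistic fitting is not bounded by any fixed positive power of the misspecification.

Let $\delta_p(\varepsilon)$ be the infimum of $|\chi(g)-\chi(g')|$ over all $n$, all threshold neurons $g$, and all spiking probabilities $g'$ with $E|g-g'|\ge\varepsilon$.

**Corollary 2.** *For $\varepsilon\le\min(p^{C_0},e^{-1/p})$,*
$$\log\frac1{\delta_p(\varepsilon)}\ \asymp\ \frac1p\,\log\frac1\varepsilon\,\log\log\frac1\varepsilon,$$
*with absolute implied constants.*

The number of digits to which the STA must be known thus grows in proportion to the mean interval between flashes.

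## 6. Discussion

Under binary flashes the STA determines the neuron, in the senses of Theorem 1, but its inversion is slightly worse than polynomially conditioned. Sparse flashes make the conditioning much worse. These are worst-case statements with unoptimized constants, and they give no useful numerical guarantee at the sample size of [4]. They concern the linear stimulus filter. The nonlinear response functions proposed in [4] are covered only as fixed terms in $U$.

The lower bounds apply to procedures that rely on the STA, including logistic maximum likelihood under misspecification. Recent polynomial-time robust learners [19, 20] use the individual observations. Theorem 4 shows that an approximate STA alone could not give their polynomial dependence on the noise level.

Several questions remain open. Our upper and lower bounds differ by a logarithmic factor in the exponent when $\log(1/\varepsilon)$ is only of order $\log(1/p)$. We do not know whether an *exact* STA can be inverted in time polynomial in $n$ and $1/\varepsilon$. It would also be interesting to treat the spike-triggered covariance and quadratic threshold neurons. Dimension-free stability is known in that case [21], but with far weaker bounds.

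## 7. Proofs

Inequalities between explicit functions of $m$ below hold because $m\ge m_0$. We also use $pm\ge1$ and $e^{-pm}\ge e^{-m}$.

### 7.1. Proof of Lemma 1

*Proof.* If $|w|\le m^{3m}$, take $F=\{0\}$. We assume from now on that $|w|>m^{3m}$.

*Step 1: a few coordinates generate the others.* Choose a maximal set $J\subset\{1,\dots,n\}$ such that the sums of $w_i$ over distinct subsets of $J$ differ by more than $2$. Given the flashes outside $J$, at most one pattern on $J$ puts $w\cdot x$ in $[a-1,a+1]$. Hence $e^{-pm}\le(1-p)^{|J|}$, and so $|J|\le m$.

By maximality, each $j\notin J$ satisfies
$$\Big|w_j-\sum_{i\in J}c_{ji}w_i\Big|\le2\quad\text{for some } c_{ji}\in\{-1,0,1\}. \tag{4}$$

*Step 2: many multiples of $w$ lie near the integer lattice.* Put $d(\theta)=\operatorname{dist}(\theta w,\mathbb Z^n)$ and $\psi(\theta)=Ee^{2\pi i\theta w\cdot x}$. Since $|\sin\pi y|\ge2\operatorname{dist}(y,\mathbb Z)$ and $q\ge p/2$,
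$$|\psi(\theta)|^2=\prod_j\big(1-4q\sin^2(\pi\theta w_j)\big)\le e^{-8p\,d(\theta)^2}.$$
The function
$$\Big(\frac{\sin(\pi y/8)}{\pi y/8}\Big)^2=8\int_{-1/8}^{1/8}(1-8|\theta|)e^{2\pi i\theta y}\,d\theta$$
is nonnegative, and it exceeds $1/2$ for $|y|\le1$. Evaluate it at $y=w\cdot x-a$ and take expectations. With $\Theta_0=\{\theta\in[0,1/8]:d(\theta)\le\sqrt m\}$, this gives
$$e^{-pm}\le32\int_0^{1/8}|\psi(\theta)|\,d\theta\le32\operatorname{Leb}(\Theta_0)+4e^{-4pm}.$$
As $4e^{-3pm}\le1/5$, we obtain $\operatorname{Leb}(\Theta_0)\ge e^{-m}/40$.

*Step 3: the nearby integer points span few dimensions.* Divide $[0,1)^J$ into cubes of side $1/(8m)$, and classify each $\theta\in\Theta_0$ by the cube containing the fractional parts of $(\theta w_i)_{i\in J}$. Some class has measure at least $e^{-m}(8m)^{-m}/40\ge\mu$, where $\mu=m^{-2m}$.

Subtract one member of this class from all its members. We obtain a set $\Theta\subset[-1/8,1/8]$ of measure at least $\mu$, on which
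$$d(\theta)\le\rho:=2\sqrt m,\qquad \operatorname{dist}(\theta w_i,\mathbb Z)\le\frac1{8m}\quad(i\in J).$$
For $\theta\in\Theta$, let $z(\theta)$ be an integer vector nearest to $\theta w$. By (4), each $j\notin J$ satisfies
$$\Big|\theta w_j-\sum_{i\in J}c_{ji}z_i(\theta)\Big|\le\frac{|J|}{8m}+\frac28<\frac12.$$
Therefore $z_j(\theta)=\sum_{i\in J}c_{ji}z_i(\theta)$ exactly. It follows that the rational subspace $F=\operatorname{span}\{z(\theta):\theta\in\Theta\}$ has dimension $r\le|J|\le m$.

Some $\theta\in\Theta$ has $|\theta|\ge\mu/2$. Hence
$$\operatorname{dist}(w,F)\le|w-z(\theta)/\theta|\le2\rho/\mu\le m^{3m}.$$
In particular, $r\ge1$.

*Step 4: the determinant.* Let $N$ be the number of distinct points $z(\theta)$ with $\theta\in\Theta$. A given point is within $\rho$ of $\theta w$ only for $\theta$ in an interval of length at most $2\rho/|w|$. Thus $N\ge\mu|w|/(2\rho)$.

Choose an orthonormal basis of $F$ whose last $r-1$ vectors are orthogonal to $w$. In this basis all $N$ points lie in the box
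$$Q=[-|w|,|w|]\times[-\rho,\rho]^{r-1}.$$
Select $r$ linearly independent points among them. The parallelepiped they span lies in $rQ$, and its translates by $F\cap\mathbb Z^n$ cover $F$. It therefore contains a measurable fundamental domain of this lattice.

The translates of that domain by the $N$ points are disjoint and lie in $(r+1)Q$. Consequently,
$$\det F\le\frac{(r+1)^r\,2|w|\,(2\rho)^{r-1}}{N}\le\frac{2(m+1)^m(4\sqrt m)^m}{\mu}\le m^{4m}.\qquad\square$$

### 7.2. Proof of Lemma 2

*Proof.* Only finitely many sets $\{w\cdot x>a\}$ occur. Represent all of them by a finite set $\mathcal A$ of thresholds, none of which is a value of $w\cdot x$. Let $t>0$ be the least number for which
$$\max_{a\in\mathcal A}P(|w\cdot x-a|\le t)\ge e^{-pm}.$$
Rescale $w$ and $\mathcal A$ so that $t=1$. Then
$$P(|w\cdot x-a|<1)<e^{-pm}\quad\text{for every }a\in\mathcal A, \tag{5}$$
and Lemma 1 applies. Let $F$ be the resulting subspace, $r$ its dimension, and $\Pi$ the orthogonal projection onto it. Write $w=\ell+\xi$ with $\ell=\Pi w$, so that $|\xi|\le m^{3m}$.

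*Step 1: typical patterns.* Take an orthonormal basis of $F$, and add $\xi/|\xi|$ to it if $\xi\ne0$. Let $G$ be the set of $x$ such that $|e\cdot(x-p\mathbf 1)|\le m$ for each of these unit vectors $e$. Hoeffding's inequality gives
$$P(G^c)\le2(m+1)e^{-2m^2}. \tag{6}$$
For $x,x'\in G$ we have
$$|\Pi(x-x')|\le m^2,\qquad |\xi\cdot(x-x')|\le B-2,\qquad\text{where } B=2m^{3m+1}+2.$$

*Step 2: shortening $\ell$.* For each vector $Z=\Pi(x-x')$ with $x,x'\in G$, impose on $u\in F$ the condition
$$u\cdot Z=\ell\cdot Z\quad\text{if }|\ell\cdot Z|\le B,\qquad\qquad u\cdot Z\ge B\quad\text{if }\ell\cdot Z>B.$$
These conditions define a polyhedron containing $\ell$. We show that it contains a point with $|u|\le3m^{9m}$. This is clear if $r=0$, so let $r\ge1$.

A minimal face of the polyhedron is an affine subspace of $F$. It is defined by equations $u\cdot Z_i=\beta_i$, where the $Z_i$ are linearly independent vectors of the above form and $|\beta_i|\le B$. Complete the $Z_i$ to a basis $Z_1,\dots,Z_r$ of $F$ using projections of coordinate vectors, and set $\beta_i=0$ for the added vectors. The solution $u$ of all $r$ equations belongs to the face, and hence to the polyhedron.

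Each $Z_i$ is the projection of an integer vector. If $\lambda_1,\dots,\lambda_r$ is a basis of the lattice $F\cap\mathbb Z^n$, then $(Z_i\cdot\lambda_j)$ is a nonsingular integer matrix. Its determinant has absolute value $\operatorname{vol}(Z_1,\dots,Z_r)\det F$, so
$$\operatorname{vol}(Z_1,\dots,Z_r)\ge1/\det F.$$
The $i$th vector of the dual basis has length $\operatorname{vol}(Z_j:j\ne i)/\operatorname{vol}(Z_1,\dots,Z_r)$, which is at most $m^{2(r-1)}\det F$. Therefore
$$|u|\le rB\,m^{2(r-1)}m^{4m}\le3m^{9m}.$$

*Step 3: the order is preserved.* Put $H(x)=(u+\xi)\cdot(x-p\mathbf 1)$. Then $\|H\|_2\le2m^{9m}$, and $|H|\le4m^{9m+2}$ on $G$. We claim that
$$H(x)-H(x')\ge\min\big(2,\;w\cdot(x-x')\big)\quad\text{if }x,x'\in G\text{ and }w\cdot x>w\cdot x'. \tag{7}$$
Let $Z=\Pi(x-x')$. If $|\ell\cdot Z|\le B$, the left side of (7) equals $w\cdot(x-x')$. If $\ell\cdot Z>B$, it is at least $B-(B-2)=2$. The case $\ell\cdot Z<-B$ would give $w\cdot(x-x')<0$, so it does not occur.

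*Step 4: the offset.* Fix $a\in\mathcal A$, and let $\tau(x)=\min(1,|w\cdot x-a|)$. If $x,x'\in G$ and $w\cdot x>a>w\cdot x'$, then (7) gives
$$H(x')+\tau(x')\le H(x)-\tau(x).$$
We can therefore choose $b$, with $|b|\le4m^{9m+2}+1$, such that $f\,(H-b)\ge\tau$ throughout $G$. If $G$ lies on one side of the threshold, one of the two extreme values of $b$ serves. In all cases $\|H-b\|_2\le m^{10m}$.

On $G$, the quantity $(1-f(H-b))_+$ is at most $1\{|w\cdot x-a|<1\}$. Off $G$, it is at most $1+|H-b|$. By (5), (6) and the Cauchy–Schwarz inequality, its expectation is at most
$$e^{-pm}+(1+m^{10m})\sqrt{2(m+1)}\,e^{-m^2}\le2e^{-pm}.\qquad\square$$

### 7.3. Proof of Theorem 1

*Proof.* Put $D=Y-Y'$. Whenever $f\in\{-1,1\}$ and $Df\ge0$, every real number $h$ satisfies
$$|D|=Dh+|D|(1-fh)\le Dh+(1-fh)_+. \tag{8}$$

In case (a), take $f=2Y-1$. In case (b), let $f$ equal $1$ where $(v-v')\cdot\tilde x>0$ and $-1$ elsewhere. In both cases $Df\ge0$, and $f$ has the form considered in Lemma 2. Apply (8) with $h=H-b$, take expectations, and use (1). This proves (3).

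In case (c), let $f_\theta$ equal $1$ where $\varphi(w\cdot x)>\theta$ and $-1$ elsewhere. Lemma 2 gives a single $H$ and an offset $b_\theta$ for each $\theta\in\Lambda$. Since $EH=0$, both $\|H\|_2$ and $|b_\theta|$ are at most $m^{10m}$.

On the event $\{Y'=\theta\}$ we have $Df_\theta\ge0$. Apply (8) on this event with $h=H-b_\theta$, and sum over $\theta$:
$$E|D|\le E[DH]-\sum_{\theta\in\Lambda}b_\theta\,E[D\,1\{Y'=\theta\}]+2Ke^{-pm}.$$
The claim follows from (1). $\square$

### 7.4. Proofs of Theorem 2 and Corollary 1

*Proof of Theorem 2.* Define
$$\Psi(v)=E\big[\log(1+e^{v\cdot\tilde x})-g(x)\,v\cdot\tilde x\big].$$
This function is nonnegative, and $\Psi(0)=\log2$. Its gradient is $\chi(g_v)-\chi(g)$, and its Hessian is at most $I/4$.

By Chebyshev's inequality, each simulated estimate has error greater than $\delta$ with conditional probability at most $\delta^2/20$. With probability at least $0.95$, therefore, $|d-\nabla\Psi(v)|\le2\delta$ in each of the first $\delta^{-2}$ steps. On this event, a step with $|d|>4\delta$ decreases $\Psi$ by at least
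$$|d|^2-2\delta|d|-|d|^2/8\ge6\delta^2.$$
The procedure thus stops within $\delta^{-2}$ steps, each costing $O(n^2\delta^{-4})$ operations. At termination, $|\chi(g_v)-\chi(g)|\le6\delta$. Part (a) or (b) of Theorem 1 gives
$$E|g-g_v|\le2e^{-pm}+6m^{-m}\le3e^{-pm}.\qquad\square$$

*Proof of Corollary 1.* By (1), $|\chi(g)-\chi(g^*)|\le\sqrt\eta$. Applying Theorem 1 to $g^*$ and $g_{\hat v}$ gives
$$E|g-g_{\hat v}|\le\eta+2e^{-pm}+2m^{10m}\sqrt\eta.$$
Put $L=\log(1/\eta)$ and $m=\lfloor L/(40\log L)\rfloor$. For small $\eta$, this $m$ is admissible and $m^{10m}\le\eta^{-1/4}$. The term $2e^{-pm}$ then dominates and has the stated form. $\square$

### 7.5. Proof of Theorem 3

*Proof.* Let $f$ be the $\pm1$ response of the neuron, and take $h=w'\cdot(x-p\mathbf 1)-b$ from Lemma 2. Then
$$|w'|\le m^{10m}/\sqrt q\le\sqrt{2m}\,m^{10m},$$
and Markov's inequality gives $P(fh\le1/2)\le4e^{-pm}$.

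Put $\lambda=\sqrt{nm}$, and round the coordinates of $\lambda w'$ to obtain an integer vector $w''$. As $|w''-\lambda w'|\le\sqrt n/2$, Hoeffding's inequality gives
$$P\big(|(w''-\lambda w')\cdot(x-p\mathbf 1)|\ge\lambda/2\big)\le2e^{-2m}\le e^{-pm}.$$
Outside these two events, $w''\cdot(x-p\mathbf 1)-\lambda b$ has the sign of $f$. Finally, $|w''|\le\sqrt n\,m^{11m}$. $\square$

### 7.6. Proofs of Theorem 4 and Corollary 2

We use the following consequence of Håstad's theorem [10]. For every sufficiently large power of two $s$, there is a threshold function $f_0:\{0,1\}^s\to\{-1,1\}$ such that each integer vector $v\in\mathbb Z^{s+1}$ with $f_0(y)\,v\cdot(1,y)>0$ for all $y$ has $\|v\|_\infty\ge s^{s/3}$. Håstad's bound is $2^{(s\log_2s)/2-O(s)}$ for inputs in $\{-1,1\}^s$, and changing the coding costs a factor $O(s)$.

For real $v$ and $\tau>0$, it follows that
$$f_0(y)\,v\cdot(1,y)\ge\tau\ \text{ for all }y\quad\Longrightarrow\quad\|v\|_\infty\ge A\tau,\qquad A=s^{s/4}. \tag{9}$$
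Indeed, rounding $(s+1)v/\tau$ to the nearest integer vector preserves all the signs.

*Proof of Theorem 4.* *Step 1: a chain of blocks.* Fix an integer vector $\gamma$ with $f_0(y)\,\gamma\cdot(1,y)>0$ for all $y$, and put $M=2\|\gamma\|_\infty$. Divide $n=2K(s+1)$ bins into blocks $x^{j,+},x^{j,-}\in\{0,1\}^{s+1}$, for $j=1,\dots,K$. Define
$$f(x)=\operatorname{sign}\Big(\frac12+\sum_{j=1}^KM^j\,\gamma\cdot(x^{j,+}-x^{j,-})\Big),\qquad g=\frac{1+f}2.$$
Call a pattern *sparse* if it contains at most $s+2$ flashes. We claim that an affine function $h$ with $fh\ge1$ on all sparse patterns has a slope of absolute value at least $A^K$.

Let $w^{j,\pm}$ be the slopes of $h$, and put $v^j=(w^{j,+}-w^{j,-})/2$ and $v^0=0$. Consider the pattern $x$ that has $(1,y)$ in block $(j,+)$ and, if $j>1$, a single further flash at position $i$ of block $(j-1,\pm)$. By the choice of $M$, we have $f(x)=f_0(y)$.

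Exchanging all the $+$ and $-$ blocks gives a pattern $\bar x$ with $f(\bar x)=-f_0(y)$. Both patterns are sparse, so
$$1\le f_0(y)\,\frac{h(x)-h(\bar x)}2=f_0(y)\big(v^j\cdot(1,y)\pm v^{j-1}_i\big).$$
Choosing $i$ and the sign to minimize the right side, we find that $f_0(y)\,v^j\cdot(1,y)\ge1+\|v^{j-1}\|_\infty$ for every $y$. By (9) and induction, $\|v^K\|_\infty\ge A^K$. This proves the claim.

*Step 2: parameters.* Put $R=k/\log(1/p)$, so that $R\ge C_0$. Let $s$ be the largest power of two with $s+2\le R/16$, and let
$$K=\Big\lfloor\frac{k}{16p(s+1)}\Big\rfloor.$$
For large $C_0$ we have $s\ge\sqrt R$. The number inside the floor is at least $p^{-1}\log(1/p)>1$, so $K\ge k/(32p(s+1))$. Hence
$$\log A^K=\frac{Ks\log s}4\ge\frac{k\log R}{512\,p},\qquad\text{that is,}\qquad A^K\ge\eta^{-2}.$$
For large $C_0$ we also have $\eta\le\varepsilon$.

Since $n\le k/(8p)$, every sparse pattern has probability at least
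$$p^{s+2}(1-p)^n\ge e^{-k/16}e^{-k/4}\ge\varepsilon^{1/3}. \tag{10}$$

*Step 3: part (a).* The flipped neuron has spiking probability $g_\eta=\eta+(1-2\eta)g$. The expected negative log-likelihood of an affine predictor $h$ satisfies
$$E\big[\log(1+e^h)-g_\eta h\big]\ge\eta\,E|h|,$$
and it equals $\log2$ at $h=0$. It therefore has a minimizer $h=\hat v\cdot\tilde x$, with $E|h|\le1/\eta$. The likelihood equations give $\chi(g_{\hat v})=\chi(g_\eta)$, and so $|\chi(g)-\chi(g_{\hat v})|\le\eta$ by (1).

By (10), $|h|\le\eta^{-1}\varepsilon^{-1/3}$ at the empty pattern and at every pattern with one flash. Each slope of $h$ is thus at most $2\eta^{-1}\varepsilon^{-1/3}<\eta^{-2}\le A^K$ in absolute value. By Step 1, some sparse pattern has $fh<1$. At that pattern, $|g-g_{\hat v}|>\sigma(-1)>1/4$. Hence
$$E|g-g_{\hat v}|\ge\varepsilon^{1/3}/4\ge2\varepsilon.$$

*Step 4: part (b).* By (10), a neuron that disagrees with $g$ with probability at most $\varepsilon$ agrees with it on every sparse pattern. If its filter is an integer vector, its threshold can be taken to be a half-integer, which gives margin at least $1/2$. By Step 1, some weight has absolute value at least $A^K/2\ge1/\eta$. $\square$

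*Proof of Corollary 2.* Put $k=\log(1/\varepsilon)$, so that $k\ge1/p$. Apply (3) with $m=m_0+\lceil p^{-1}\log(4/\varepsilon)\rceil$. This gives $\delta_p(\varepsilon)\ge(\varepsilon/2)m^{-10m}$. Since $m=O(k/p)$ and $\log m=O(\log k)$, the upper bound on $\log(1/\delta_p(\varepsilon))$ follows.

For the lower bound, Theorem 4 gives $\delta_p(\varepsilon)\le\eta$, and $k/\log(1/p)\ge k/\log k\ge\sqrt k$. $\square$

## References

1. Chow CK. On the characterization of threshold functions. *Proceedings of the Symposium on Switching Circuit Theory and Logical Design*, 1961.
2. Chichilnisky EJ. A simple white noise analysis of neuronal light responses. *Network* 2001; 12.
3. Paninski L. Convergence properties of three spike-triggered analysis techniques. *Network* 2003; 14.
4. Luo X, Gee S, Sohal V, Small D. A point-process response model for spike trains from single neurons in neural circuits under optogenetic stimulation. *Statistics in Medicine* 2016; 35. First posted on arXiv in 2012.
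5. Goldberg PW. A bound on the precision required to estimate a Boolean perceptron from its average satisfying assignment. *SIAM Journal on Discrete Mathematics* 2006; 20.
6. O'Donnell R, Servedio RA. The Chow parameters problem. *SIAM Journal on Computing* 2011; 40.
7. De A, Diakonikolas I, Feldman V, Servedio RA. Nearly optimal solutions for the Chow parameters problem and low-weight approximation of halfspaces. *Journal of the ACM* 2014; 61.
8. Servedio RA. Every linear threshold function has a low-weight approximator. *Computational Complexity* 2007; 16.
9. Diakonikolas I, Servedio RA. Improved approximation of linear threshold functions. *Computational Complexity* 2013; 22.
10. Håstad J. On the size of weights for threshold gates. *SIAM Journal on Discrete Mathematics* 1994; 7.
11. Tao T, Vu V. Inverse Littlewood–Offord theorems and the condition number of random discrete matrices. *Annals of Mathematics* 2009; 169.
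12. Halász G. Estimates for the concentration function of combinatorial number theory and probability. *Periodica Mathematica Hungarica* 1977; 8.
13. Rudelson M, Vershynin R. The Littlewood–Offord problem and invertibility of random matrices. *Advances in Mathematics* 2008; 218.
14. Nguyen H, Vu V. Optimal inverse Littlewood–Offord theorems. *Advances in Mathematics* 2011; 226.
15. Muroga S, Toda I, Takasu S. Theory of majority decision elements. *Journal of the Franklin Institute* 1961; 271.
16. Kalai AT, Sastry R. The Isotron algorithm: high-dimensional isotonic regression. *Conference on Learning Theory*, 2009.
17. Gollakota A, Gopalan P, Klivans AR, Stavropoulos K. Agnostically learning single-index models using omnipredictors. arXiv:2306.10615, 2023.
18. Ramirez AD, Paninski L. Fast inference in generalized linear models via expected log-likelihoods. *Journal of Computational Neuroscience* 2014; 36.
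19. Chandrasekaran G, Klivans AR, Stavropoulos K, Vasilyan A. A fully polynomial-time algorithm for robustly learning halfspaces over the hypercube. arXiv:2511.07244, 2025.
20. Near-optimal robust learning of halfspaces over the hypercube. arXiv:2612.31815, 2026.
21. Diakonikolas I, Kane DM. Degree-$d$ Chow parameters robustly determine degree-$d$ PTFs (and algorithmic applications). *Symposium on Theory of Computing*, 2019.
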